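# Stationary directed polymers with signed, complex and quaternionic weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sums over directed paths with random signs or phases have been predicted since the 1980s to have Kardar–Parisi–Zhang fluctuations in dimension 1+1. We prove the predicted exponents for a two-parameter family of models over each of $\mathbb R$, $\mathbb C$ and $\mathbb H$. We compute the free energy in every direction. We show that $\log|Z|$ has variance of order $n^{2/3}$, that its upper tail has the exponent and the constant of the GUE Tracy–Widom law, and that the intensity $|Z|^2$ wanders on the scale $n^{2/3}$. Stationary measures come from Gibbs measures on down-right paths and a Cauchy type identity. Two small-ball estimates replace the monotonicity of positive polymers.

## 1. Introduction and main results

### 1.1. Preface

Nguyen, Spivak and Shklovskii [NSS85] described tunneling through a disordered insulator by a sum over directed paths whose weights have random signs. Magnetic fields lead to complex weights, and spin-orbit scattering to quaternionic ones [MK92]. The basic question is whether interference between paths changes the universality class. Medina, Kardar, Shapir and Wang [MKSW89] argued that in dimension 1+1 it does not, so that the exponents should take the Kardar–Parisi–Zhang (KPZ) values $1/3$ and $2/3$. Zhang [Zha89] proposed a different class, with transversal exponent $3/4$. Later simulations support the KPZ values [Gel91, MK92, SOP07].

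For positive weights, these exponents are known for solvable models, starting with [Sep12]. Complex weights are understood on trees [DES93]. On the lattice, the phases can sometimes be removed exactly. For instance, in the unitarily invariant model of [SKR92] the intensity has the law of a positive polymer. Apart from such reductions, we know of no signed or complex model on $\mathbb Z^2$ for which either exponent has been established.

Our starting point is the work of Barraquand and Ouyang [BO25] on polymers with positive definite matrix weights, which builds on [BCY24]. They place a Gibbs measure on the partition functions along each down-right path. Consistency under local moves then reduces to a Cauchy type identity, obtained from a change of variables that preserves an invariant reference measure. This argument needs the Boltzmann weights to be positive, but not the partition functions. We carry it out on the multiplicative group of $\mathbb R$, $\mathbb C$ or $\mathbb H$.

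The usual passage from stationarity to exponents relies on monotonicity, which fails here: a sum over paths can be much smaller than one of its terms. Instead, we turn the stationary measures into a nonnegative martingale, and show that it dominates every single endpoint.

Our results concern one solvable family. We do not prove universality in the weights, nor convergence to the Tracy–Widom law.

### 1.2. The model

**1.2.1. Notations.** Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, of real dimension $D$. The measure $d\mu(z)=|z|^{-D}dz$ on $\mathbb F^\times$ is invariant under inversion and under left and right multiplication. For $0<a<D$ set
$$\Gamma_D(a)=\frac{\Gamma(a/2)}{\Gamma((D-a)/2)},\qquad \Psi=(\log\Gamma_D)'.$$
The Riesz composition formula [Ste70, Ch. V, §1] states that for $a,b>0$ with $a+b<D$,
$$\mathsf B(a,b):=\int_{\mathbb F^\times}|z|^a|1-z|^{b-D}d\mu(z)=\pi^{D/2}\,\frac{\Gamma_D(a)\Gamma_D(b)}{\Gamma_D(a+b)}.\tag{1.1}$$
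Let $\mathrm{Beta}_{\mathbb F}(a,b)$ be the law with $\mu$-density $p_{a,b}(z)=|z|^a|1-z|^{b-D}/\mathsf B(a,b)$. Its support is all of $\mathbb F$. By (1.1),
$$|z|^{a'-a}p_{a,b}(z)=\exp\Big(\int_a^{a'}\big(\Psi(r)-\Psi(r+b)\big)dr\Big)\,p_{a',b}(z).\tag{1.2}$$
The *level* of $x\in\mathbb Z^2$ is $\langle x\rangle=x_1+x_2$, and its *direction* is $x_1/\langle x\rangle$. We write $L_n=\{\mathbf y_0,\dots,\mathbf y_n\}$, where $\mathbf y_k=(k,n-k)$.

**1.2.2. Partition functions.**

**Definition 1.1.** Fix $\alpha,\beta>0$ with $\gamma:=D-\alpha-\beta>0$. Let $(B_x)_{x\in\mathbb Z^2}$ be independent $\mathrm{Beta}_{\mathbb F}(\alpha,\beta)$ variables. Give weight $B_x$ to the edge $x\to x+e_1$ and weight $1-B_x$ to the edge $x\to x+e_2$. The partition function $Z(x,y)$ is the sum, over up-right paths from $x$ to $y$, of the product of the edge weights taken from left to right.

This is the analogue over $\mathbb F$ of the beta random walk of [BC17]. The ratio of the two path weights around a plaquette has full support in $\mathbb F$, so no gauge transformation makes the weights positive. The cancellations are large: $\sum_{y\in L_n}Z(0,y)=1$, whereas the largest term grows exponentially.

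### 1.3. Stationary measures

Given a terminal condition $H:L_n\to\mathbb F^\times$, extend it to the sites of $\mathbb Z^2_{\ge0}$ of lower level by $H(x)=\sum_{y\in L_n}Z(x,y)H(y)$. Equivalently,
$$H(x)=B_xH(x+e_1)+(1-B_x)H(x+e_2).\tag{1.3}$$
The *ratios* of $H$ along $L_n$ are $\rho_k=H(\mathbf y_{k-1})H(\mathbf y_k)^{-1}$.

**Definition 1.2 (Gibbs measure).** Let $s\in(0,\gamma)$. The edges $\{x,x+e_1\}$ and $\{x,x+e_2\}$ have the respective Boltzmann weights
$$p_{\alpha+s,\beta}\big(H(x)H(x+e_1)^{-1}\big),\qquad p_{s,\alpha}\big(H(x+e_2)H(x)^{-1}\big).$$
Under the Gibbs measure of a down-right path from $\mathbf y_0$ to $\mathbf y_n$, we have $H(\mathbf y_0)=1$, and the joint $\mu$-density of the other values is the product of the weights along the path. It is the law of a multiplicative random walk.

**Theorem 1.3.** Suppose that $H(\mathbf y_0)=1$ and that the $\rho_k$ are independent $\mathrm{Beta}_{\mathbb F}(s,\alpha+\beta)$ variables, independent of $B$. Then $H$ has the Gibbs law along every down-right path from $\mathbf y_0$ to $\mathbf y_n$ staying at levels at most $n$. In particular, $H(0,n-1)^{-1}\sim\mathrm{Beta}_{\mathbb F}(s,\alpha)$, the ratios along $L_{n-1}$ are $\mathrm{Beta}_{\mathbb F}(s,\alpha+\beta)$, and all these variables are independent.

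Theorem 1.3 is proven in Section 2.2. Its positive counterpart appears in [BRS19, CN18].

### 1.4. Fluctuation exponents

For $s\in(0,\gamma)$ and $y$ in the open quadrant, define
$$u(s)=\Psi(\alpha+s)-\Psi(\alpha+\beta+s),\qquad v(s)=\Psi(\alpha+s)-\Psi(s),$$
$$\ell_s(y)=u(s)y_1+v(s)y_2,\qquad f(y)=\min_{0<s<\gamma}\ell_s(y).$$
Put $m=u-v$, $\xi=-v'/m'$ and $q=-m'\xi'$. By Lemma 2.1, $q>0$, and the minimum is attained at the unique $s(y)$ for which $\xi(s(y))$ is the direction of $y$. Set
$$\sigma(y)=\big(\tfrac12q(s(y))\langle y\rangle\big)^{1/3},\qquad \chi(y)=\frac{\log|Z(0,y)|-f(y)}{\sigma(y)}.$$

**Theorem 1.4.** Fix $\delta\in(0,1/2)$. There exist $c,C>0$ such that, for all large $n$ and all $y\in L_n$ with direction in $[\delta,1-\delta]$,
$$\mathbb E\,e^{c|\chi(y)|}\le C,\qquad c\,n^{2/3}\le\operatorname{Var}\log|Z(0,y)|\le C\,n^{2/3}.\tag{1.4}$$
Moreover, uniformly in such $y$,
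$$\log\mathbb P(\chi(y)>t)=-\big(\tfrac43+o(1)\big)t^{3/2}\qquad\text{as }t\to\infty\text{ with }t\le n^{1/20}.\tag{1.5}$$

Theorem 1.4 is proven in Section 5. By the Borel–Cantelli lemma, $f$ is the almost sure free energy. For example, if $\mathbb F=\mathbb C$ and $\alpha=\beta=2/3$, then $f(1,1)=2\Psi(1)-2\Psi(1/3)=3\log3$, so that $|Z(0,(n,n))|^{1/n}\to27$.

Next, consider the normalized intensity
$$Q_n(k)=\frac{|Z(0,\mathbf y_k)|^2}{\sum_{j=0}^n|Z(0,\mathbf y_j)|^2},\qquad 0\le k\le n,$$
and let $\xi_*=\xi(\gamma/2)$.

**Theorem 1.5.** There exist $c,C>0$ such that, for all $t\ge1$ and all large $n$,
$$\mathbb P\Big(Q_n\big(|k-n\xi_*|>tn^{2/3}\big)>e^{-n^{1/3}}\Big)\le Ce^{-ct^2}.\tag{1.6}$$
Conversely, for every $t\ge1$,
$$\liminf_{n\to\infty}\mathbb P\Big(Q_n\big(|k-n\xi_*|\le tn^{2/3}\big)\le e^{-n^{1/3}}\Big)>0.\tag{1.7}$$
In particular, $\mathbb E\sum_k(k-n\xi_*)^2Q_n(k)$ is of exact order $n^{4/3}$.

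Theorem 1.5 is proven in Section 6.

**Remark 1.6.** Let $P$ be the matrix of edge weights in a finite rectangle, and let $\mathcal D=1-\lambda P$ with $\lambda>0$. Then $\mathcal D^{-1}(x,y)=\lambda^{\langle y-x\rangle}Z(x,y)$. Thus Theorem 1.4 also describes the zero-energy Green function of the self-adjoint operator $\left(\begin{smallmatrix}0&\mathcal D\\ \mathcal D^*&0\end{smallmatrix}\right)$, a random hopping model on the hexagonal lattice.

### Outline of the rest of the paper

Section 2 establishes stationarity and constructs the martingale. Section 3 bounds destructive interference. Section 4 studies the maximum of $\log|Z|$ over a line, and Sections 5 and 6 deduce the two exponents.

Constants $c,C>0$ depend only on $D,\alpha,\beta,\delta$. From Corollary 3.3 on, $n$ is larger than such a constant. We write $S_\delta=\xi^{-1}([\delta,1-\delta])$. We shall also need
$$G(x,y)=Z(x+e_1,y)-Z(x+e_2,y).$$
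**The letter $J$ stands for either $Z$ or $G$**, and we prove Theorem 1.4 for both.

## 2. Gibbs measures and a martingale

### 2.1. Preliminaries

Let $\tau_s(y)=y_1-\xi(s)\langle y\rangle$ be the transversal coordinate. Direct differentiation gives
$$\partial_s\ell_s(y)=m'(s)\tau_s(y),\qquad \partial_s^2\ell_s(y)=q(s)\langle y\rangle+m''(s)\tau_s(y).\tag{2.1}$$

**Lemma 2.1.** We have $m'>0$ and $\xi'<0$, and $\xi$ maps $(0,\gamma)$ onto $(0,1)$. If $s\in S_\delta$ and $y$ has direction in $[\delta,1-\delta]$, then
$$0\le\ell_s(y)-f(y)\le C\,\tau_s(y)^2/\langle y\rangle.\tag{2.2}$$

*Proof.* The function
$$g(r)=-\Psi''(r)=\sum_{k\ge0}\Big(\frac2{(r+2k)^3}+\frac2{(D-r+2k)^3}\Big)$$
is positive on $(0,D)$. It is strictly log-convex, as a sum of strictly log-convex functions. We have
$$u'(s)=\int_{s+\alpha}^{s+\alpha+\beta}g,\qquad -v'(s)=\int_s^{s+\alpha}g,$$
so $m'>0$. The ratios $u''/u'$ and $v''/v'$ are weighted averages of the strictly increasing function $g'/g$ over these two intervals. Hence $u''/u'>v''/v'$, which means $\xi'<0$. Since $g$ is not integrable at $0$ or at $D$, we get $\xi(0+)=1$ and $\xi(\gamma-)=0$.

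By (2.1), $s(y)$ is therefore the unique minimizer of $\ell_s(y)$, and $|s-s(y)|\le C|\tau_s(y)|/\langle y\rangle$. Taylor's formula at $s(y)$ gives (2.2). ∎

### 2.2. Cauchy type identity and local moves

**Lemma 2.2 (Cauchy type identity).** For distinct $h_1,h_2\in\mathbb F^\times$,
$$\int p_{\alpha+s,\beta}(h_2\kappa^{-1})\,p_{s,\alpha}(\kappa h_1^{-1})\,d\mu(\kappa)=\int p_{\alpha+s,\beta}(zh_1^{-1})\,p_{s,\alpha}(h_2z^{-1})\,d\mu(z)=p_{s,\alpha+\beta}(h_2h_1^{-1}).$$
After normalization, the second integrand is the $\mu$-density of $B_0h_1+(1-B_0)h_2$.

*Proof.* We use the change of variables $z=h_1\kappa^{-1}h_2$, which plays the role of the one in [BO25, Lemma 2.1]. It preserves $\mu$. Moreover $h_2z^{-1}=\kappa h_1^{-1}$, and $zh_1^{-1}$ is conjugate to $h_2\kappa^{-1}$ in the group $\mathbb F^\times$. The densities $p_{a,b}$ are invariant under conjugation, so the two integrals agree.

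The measure in the second integral is
$$\frac{|h_1|^{\gamma-s}|h_2|^s}{\mathsf B(\alpha+s,\beta)\mathsf B(s,\alpha)}\,|z-h_1|^{\beta-D}|z-h_2|^{\alpha-D}\,dz.$$
Substituting $z=h_2+w(h_1-h_2)$ turns it into
$$\frac{\mathsf B(\alpha,\beta)\,|h_1|^{\gamma-s}|h_2|^s|h_1-h_2|^{-\gamma}}{\mathsf B(\alpha+s,\beta)\mathsf B(s,\alpha)}\;p_{\alpha,\beta}(w)\,d\mu(w).$$
By (1.1), the prefactor equals $p_{s,\alpha+\beta}(h_2h_1^{-1})$. ∎

As an integral formula, Lemma 2.2 is the conformal star-triangle relation used in [Zam80].

*Proof of Theorem 1.3.* Consider the zigzag through $L_n$ whose other vertices have level $n+1$. By Lemma 2.2, the marginal on $L_n$ of its Gibbs measure is the prescribed terminal law. We may thus assume that $H$ has the Gibbs law on this zigzag, independently of $B$.

Every path in the statement is reached from the zigzag by moves that replace a corner $x+e_1+e_2$ with $x$. Put $h_i=H(x+e_i)$. Integrating out $H(x+e_1+e_2)$ replaces the two adjacent weights with $p_{s,\alpha+\beta}(h_2h_1^{-1})$. The variable $B_x$ is independent of the values on the current path. By Lemma 2.2, sampling $H(x)$ through (1.3) then produces the two weights adjacent to $x$. So each move preserves the Gibbs law.

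For the last assertion, take the zigzag between $L_n$ and $L_{n-1}$, and integrate out $H(\mathbf y_1),\dots,H(\mathbf y_n)$. ∎

### 2.3. A martingale

Let $s_1,s_2\in S_{\delta/2}$ and $\theta=s_2-s_1$, with $|\theta|$ smaller than a suitable constant. For $0\le j\le n$, let $\mathsf P_j$ be the law under which the $\rho_k$ are independent, with
$$\rho_k\sim\mathrm{Beta}_{\mathbb F}(s_1,\alpha+\beta)\ \text{ for }k\le j,\qquad \rho_k\sim\mathrm{Beta}_{\mathbb F}(s_2,\alpha+\beta)\ \text{ for }k>j.$$
The expectation $\mathsf E_j$ acts on the $\rho_k$ only. Define
$$R_j=\frac{\big|\sum_kJ(0,\mathbf y_k)H(\mathbf y_k)\big|}{|H(\mathbf y_j)|},\qquad W_n=\exp\Big(-\int_{s_1}^{s_2}\ell_r(\mathbf y_j)\,dr\Big)\,\mathsf E_j\big[R_j^\theta\big].$$
The variable $R_j$ depends on $H$ only through its ratios.

**Proposition 2.3.** $W_n$ does not depend on $j$. The sequence $(W_n)_{n\ge1}$ is a nonnegative martingale for $\mathcal F_n=\sigma(B_x:\langle x\rangle<n)$, and $c\le\mathbb EW_n\le C$.

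*Proof.* We have $R_j=R_{j-1}|\rho_j|$. By (1.2),
$$\mathsf E_j[R_j^\theta]=\exp\Big(\int_{s_1}^{s_2}m\Big)\,\mathsf E_{j-1}[R_{j-1}^\theta].$$
Since $\ell_r(\mathbf y_j)-\ell_r(\mathbf y_{j-1})=m(r)$, the first claim follows.

Now compute $W_{n+1}$ with $j=0$ and $H(0,n+1)=1$. The terminal condition is then stationary with parameter $s_2$, and
$$\sum_{y\in L_{n+1}}J(0,y)H(y)=\sum_{y\in L_n}J(0,y)H(y).$$
The values of $H$ on $L_n$ are independent of $\mathcal F_n$, and their law is given by Theorem 1.3. By (1.2), $\mathbb E|H(0,n)|^\theta=\exp\int_{s_1}^{s_2}v$. This proves $\mathbb E[W_{n+1}\mid\mathcal F_n]=W_n$.

For $J=Z$, the same computation gives $\mathbb EW_1=1$. For $J=G$, we have $W_1=\exp(-\int_{s_1}^{s_2}v)\,\mathsf E_0|\rho_1^{-1}-1|^\theta$, which lies in $[c,C]$ for small $|\theta|$. ∎

For positive models, the identity $\mathbb EW_n=1$ corresponds to the generating function of Rains [Rai00]. Its proof by a change of measure and its use for tail bounds are due to Emrah, Janjigian and Seppäläinen [EJS20]; see also [LS23].

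## 3. Bounds on destructive interference

### 3.1. Interference at a bulk site

The first estimate is a one-site bound of the kind used in [AM93]. Let $\langle x\rangle\le\langle z\rangle<\langle y\rangle$, with both inequalities strict if $J=G$. Define
$$\Delta_J(x,z,y)=\log^+\frac{|J(x,z)|\,|G(z,y)|}{|J(x,y)|},$$
with the value $0$ when the numerator vanishes.

**Lemma 3.1.** We have
$$\mathbb E\big[e^{c\Delta_J(x,z,y)}\,\big|\,B_w,\ w\ne z\big]\le C.\tag{3.1}$$
Consequently, if $y-x\in\mathbb Z_{\ge0}^2\setminus\{0\}$ and $t\ge0$, then
$$\mathbb P\big(\log|J(x,y)|\le-C(\langle y-x\rangle+t)\big)\le e^{-t}.\tag{3.2}$$

*Proof.* Write $J(x,y)=J(x,z)B_zG(z,y)+A$, where $J(x,z)$, $G(z,y)$ and $A$ do not depend on $B_z$. If $J(x,z)G(z,y)\neq0$, then
$$|J(x,y)|=|J(x,z)|\,|G(z,y)|\,|B_z-A'|$$
for some $A'$ not depending on $B_z$. The Lebesgue density of $B_z$ belongs to $L^p$ for some $p>1$. Hölder's inequality gives $\sup_{A'}\mathbb E|B_z-A'|^{-c}\le C$, which proves (3.1).

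Let $x=z_0,\dots,z_N=y$ be an up-right path. Since $G(z_{i-1},z_i)=\pm1$,
$$-\log|G(x,y)|\le\sum_{i=1}^{N-1}\Delta_G(z_{i-1},z_i,y).$$
The terms with index larger than $i$ do not depend on $B_{z_i}$. Integrating $B_{z_1},B_{z_2},\dots$ in this order gives $\mathbb E|G(x,y)|^{-c}\le C^N$. The case $z=x$ of (3.1) extends this to $Z$. Markov's inequality gives (3.2). ∎

### 3.2. Interference at the terminal line

**Lemma 3.2.** If $\theta>0$, then for every environment,
$$W_n\ge c\max_{y\in L_n}|J(0,y)|^\theta\exp\Big(-\int_{s_1}^{s_2}\ell_r(y)\,dr\Big).$$

*Proof.* Since $W_n$ does not depend on $j$, it suffices to find a constant $\varepsilon>0$ such that, for every $j$ with $J(0,\mathbf y_j)\ne0$,
$$\mathsf P_j\big(R_j\le\varepsilon|J(0,\mathbf y_j)|\big)\le\tfrac12.\tag{3.3}$$
To include $j=0$ and $j=n$, add two dummy sites with coefficient zero, with independent ratios $\rho_0,\rho_{n+1}$ of the same type.

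Normalize $H(\mathbf y_{j+1})=1$, and condition on all ratios except $\rho_j$ and $\rho_{j+1}$. Then $H(\mathbf y_j)=\rho_{j+1}$, and every other value of $H$ is a function of $w=\rho_j\rho_{j+1}$. Hence
$$\frac{R_j}{|J(0,\mathbf y_j)|}=\big|1-A(w)\rho_{j+1}^{-1}\big|$$
for some function $A$. The map $(\rho_j,\rho_{j+1})\mapsto(w,\rho_{j+1})$ preserves $\mu\otimes\mu$. So for $\varepsilon\le1/2$, the part of the event in (3.3) on which $\big|\log|w|\big|\le L$ has $\mu\otimes\mu$-measure at most $CL\varepsilon^D$, whatever $A$ is.

The densities $p_{s,\alpha+\beta}$, $s\in S_{\delta/2}$, are dominated by a single $\mu$-integrable function. We can therefore choose $L$ so that $\mathsf P_j(|\log|w||>L)\le1/4$, and then $\varepsilon$ so that the remaining part has probability at most $1/4$. ∎

**Corollary 3.3.** For $s\in S_\delta$ and $t\ge0$,
$$\mathbb P\Big(\max_{1\le\langle y\rangle\le n}\big(\log|J(0,y)|-\ell_s(y)\big)\ge tn^{1/3}\Big)\le Ce^{-t}.$$

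*Proof.* Take $\theta=n^{-1/3}$. By (2.1), for each $y\in\mathbb Z^2_{\ge0}$ of level at most $n$, the integral of $\ell_r(y)-\ell_s(y)$ over one of $[s-\theta,s]$ and $[s,s+\theta]$ is at most $Cn\theta^3=C$. Apply Lemma 3.2 and Doob's inequality to the two corresponding martingales. ∎

## 4. The maximum over a line

Fix $s\in S_\delta$, and write $q=q(s)$ and $\eta=n^{-1/3}$. For $b\in\mathbb Z$, *block $b$* consists of the $y\in L_n$ with $\tau_s(y)/n^{2/3}\in[b-\frac12,b+\frac12)$. Only nonempty blocks are considered. Define
$$X_b=\eta\max_{y\in\text{block }b}\big(\log|J(0,y)|-\ell_s(y)\big).$$

### 4.1. Upper bounds

**Lemma 4.1.** There is a constant $c_0>0$ such that, for all $b$ and $0<K\le n^{1/20}$,
$$\mathbb Ee^{KX_b}\le C\exp\big(qK^3/24-c_0Kb^2\big).$$

*Proof.* Let $[s_1,s_2]$ have length $\theta=K\eta$ and midpoint $s'=s-\varepsilon b\eta$, where $\varepsilon$ is a small constant. Since $|b|\eta\le2$, this interval lies in $S_{\delta/2}$.

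In block $b$ we have $b\,\tau_s(y)\ge b^2n^{2/3}/2$. By (2.1), for small $\varepsilon$,
$$\ell_{s'}(y)-\ell_s(y)\le\big(-c\varepsilon+C\varepsilon^2\big)b^2n^{1/3}\le-2c_0b^2n^{1/3}.$$
For $r\in[s_1,s_2]$, (2.1) also gives $\partial_r^2\ell_r(y)=qn+O((1+|b|+K)n^{2/3})$. By the midpoint rule,
$$\int_{s_1}^{s_2}\ell_r(y)\,dr=\theta\,\ell_{s'}(y)+\frac{qK^3}{24}+O\big((1+|b|+K)K^3\eta\big).\tag{4.1}$$
The error is at most $1+c_0Kb^2$. Now use Lemma 3.2 and $\mathbb EW_n\le C$. ∎

Let $M=\max_bX_b$, attained at $b_*$, and let $\mathcal A=\max_b(X_b+c_0b^2/2)$. Summing the case $K=1$ over $b$ gives
$$\mathbb Ee^{\mathcal A}\le C.\tag{4.2}$$

### 4.2. Lower bounds

**Proposition 4.2.**

(i) $\mathbb E\exp\big(c(|M|+b_*^2)\big)\le C$.

(ii) For $1\le K\le n^{1/20}$, there is a deterministic $b$ with $b^2\le CK$ and
$$\mathbb Ee^{KX_b}\ge\exp\big(qK^3/24-CK^2\big).$$

*Proof.* Let either $K=-1$ or $1\le K\le n^{1/20}$. Put $\theta=K\eta$, $s_1=s-\theta/2$ and $s_2=s+\theta/2$. Let $j$ be an integer nearest to $n\xi(s)$. Sample the ratios from $\mathsf P_j$, independently of $B$, and normalize $H(\mathbf y_j)=1$. Define
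$$V(y)=\log|H(y)|+\ell_s(y)-\ell_s(\mathbf y_j),\qquad Y_b=\eta\max_{\text{block }b}V,\qquad T=\max_b(X_b+Y_b).$$

**Step 1: moments of $T$.** The triangle inequality gives
$$R_j\le(n+1)\exp\big(\ell_s(\mathbf y_j)+n^{1/3}T\big).$$
As in (4.1), $\int_{s_1}^{s_2}\ell_r(\mathbf y_j)dr=\theta\ell_s(\mathbf y_j)+qK^3/24+o(1)$. Also $(n+1)^\theta=1+o(1)$. Proposition 2.3 therefore yields
$$\mathbb Ee^{-T}\le C\quad(K=-1),\qquad\quad \mathbb Ee^{KT}\ge c\,e^{qK^3/24}\quad(K\ge1).\tag{4.3}$$

**Step 2: moments of $Y_b$.** The process $V$ is a two-sided random walk started at $\mathbf y_j$. By (1.2), the logarithmic moment generating functions at $\lambda$ of a left step and of a right step are
$$\int_{s_1}^{s_1+\lambda}\big(m(r)-m(s)\big)dr,\qquad-\int_{s_2-\lambda}^{s_2}\big(m(r)-m(s)\big)dr.$$
Both are $O(\theta^2)$ for $|\lambda|\le2|\theta|$, and both are $O(|\theta|^3)$ for $\lambda=\theta$.

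The walk needs $O(|b|n^{2/3})$ steps to reach block $b$, and $O(n^{2/3})$ steps to cross it. Apply Doob's $L^2$ inequality to the exponential martingale inside the block. We obtain
$$\mathbb Ee^{Y_b}\le Ce^{C|b|}\quad(K=-1),\qquad\quad\mathbb Ee^{KY_b}\le e^{CK^2+|b|}\quad(K\ge1).\tag{4.4}$$

**Step 3: proof of (i).** Take $K=-1$ and $\mathcal C=\max_b(Y_b-c_0b^2/4)$. Then $\mathbb Ee^{\mathcal C}\le C$ by (4.4). Averaging the bounds $X_b\le M$ and $X_b\le\mathcal A-c_0b^2/2$ gives $T\le(M+\mathcal A)/2+\mathcal C$. Thus
$$2T-\mathcal A-2\mathcal C\le M\le\mathcal A,\qquad c_0b_*^2/2\le\mathcal A-M.$$
Claim (i) follows from (4.2), (4.3) and Hölder's inequality.

**Step 4: proof of (ii).** The variables $X_b$ and $Y_b$ are independent. By (4.3) and (4.4),
$$c\,e^{qK^3/24}\le\sum_be^{CK^2+|b|}\,\mathbb Ee^{KX_b}.$$
By Lemma 4.1, if $L$ is a large enough constant, the terms with $b^2>LK$ contribute at most half of the left side. There are $O(\sqrt K)$ other terms, and the largest of them satisfies (ii). ∎

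## 5. Fluctuations of the free energy

In this section, $y\in L_n$ has direction in $[\delta,1-\delta]$, and $\chi=(\log|J(0,y)|-f(y))/\sigma(y)$. Note that $\sigma(y)$ is of order $n^{1/3}$. Earlier results are applied with $\delta/2$ in place of $\delta$ when needed.

### 5.1. The lower tail

Proposition 4.2 produces a good endpoint, but does not let us choose it. To reach $y$, we repeatedly cover half of the remaining distance and then aim at $y$ again.

**Proposition 5.1.** For $t\ge1$, we have $\mathbb P(\chi\le-Ct)\le Ce^{-ct}$.

*Proof.* Let $n_0=n$ and $n_{i+1}=\lceil n_i/2\rceil$. Let $I$ be the first index with $n_I\le tn^{1/3}$. Then
$$\sum_{i<I}n_i^{1/3}\le Cn^{1/3},\qquad\sum_{i<I}\frac1{n_i}\le\frac C{tn^{1/3}}.\tag{5.1}$$
Put $x^0=0$, $J_0=J$, and $J_i=G$ for $i\ge1$. Suppose that $i<I$ and that $x^i$ has been chosen, with $\langle y-x^i\rangle=n_i$. If the direction of $y-x^i$ is outside $[\delta/2,1-\delta/2]$, stop. Otherwise let $s=s(y-x^i)$, and let $x^{i+1}$ maximize
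$$\log|J_i(x^i,z)|-\ell_s(z-x^i)\qquad\text{over }z\in x^i+L_{n_i-n_{i+1}}.$$
Denote by $M_i$ and $b_i$ the corresponding values of $M$ and $b_*$, and set
$$\Xi_i=1+|M_i|+b_i^2+\Delta_{J_i}(x^i,x^{i+1},y).$$
Set $\Xi_i=0$ once the construction has stopped.

Each point $x^i$ is determined by the weights at levels below its own. Proposition 4.2(i) and (3.1) therefore give $\mathbb Ee^{c\Xi_i}\le C$. By Jensen's inequality and (5.1), for any constant $\varepsilon>0$, the event
$$\sum_{i<I}n_i^{1/3}\,\Xi_i\le\varepsilon tn^{1/3}\tag{5.2}$$
has probability at least $1-Ce^{-c\varepsilon t}$.

At step $i$, we have $\tau_s(y-x^i)=0$, so that $|\tau_s(y-x^{i+1})|\le(|b_i|+1)n_i^{2/3}$. The direction thus changes by at most $C\,\Xi_i^{1/2}n_i^{-1/3}$. On the event (5.2), the Cauchy–Schwarz inequality and (5.1) bound the total change by $C\sqrt\varepsilon$. Fix $\varepsilon$ so that this is less than $\delta/2$. The construction then reaches $x^I$.

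Let $F_i=\log|J_i(x^i,y)|-f(y-x^i)$. At step $i$,
$$f(y-x^i)=\ell_s(x^{i+1}-x^i)+\ell_s(y-x^{i+1}).$$
The definition of $\Delta$ and (2.2) give $F_i\ge F_{i+1}-Cn_i^{1/3}\Xi_i$. Hence $F_0\ge F_I-Ctn^{1/3}$ on the event (5.2). Finally, apply (3.2) conditionally on $x^I$. It shows that $F_I\ge-Ctn^{1/3}$, except with probability $e^{-t}$. ∎

### 5.2. Exponential moments

**Proposition 5.2.** There is a constant $K_0$ such that, for $K_0\le K\le n^{1/30}$,
$$\frac{K^3}{12}-CK^{5/2}\le\log\mathbb Ee^{K\chi}\le\frac{K^3}{12}+C.$$

*Proof.* Take $s=s(y)$, so that $y$ lies in block $0$ and $\sigma(y)^3=qn/2$. The upper bound is Lemma 4.1 with $Kn^{1/3}/\sigma(y)$ in place of $K$.

For the lower bound, let $r=\lfloor(1-K^{-1/2})n\rfloor$ and $K'=Kr^{1/3}/\sigma(y)$. Apply Proposition 4.2(ii) on the line $L_r$. It gives a block $b$ with $b^2\le CK$ and
$$\log\mathbb Ee^{K'X_b}\ge\frac rn\,\frac{K^3}{12}-CK^2\ge\frac{K^3}{12}-CK^{5/2}.$$
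Let $z$ be the maximizer in this block. Both $z$ and $X_b$ are $\mathcal F_r$-measurable. The direction of $y-z$ differs from that of $y$ by $O(Kn^{-1/3})$. By (2.2),
$$\ell_s(y-z)-f(y-z)\le\frac{CKn^{4/3}}{n-r}\le CK^{3/2}n^{1/3}.$$
By Proposition 5.1 and (3.1), with probability at least $1/2$ given $\mathcal F_r$, we have
$$\log|G(z,y)|\ge f(y-z)-Cn^{1/3}\qquad\text{and}\qquad\Delta_J(0,z,y)\le C.$$
On this event, $K\chi\ge K'X_b-CK^{5/2}$. Taking exponential moments completes the proof. ∎

### 5.3. Proof of Theorem 1.4

Propositions 5.1 and 5.2 give $\mathbb Ee^{c|\chi|}\le C$, and hence the upper bound on the variance.

Consider any sequence of pairs $(y,t)$ with $t\to\infty$ and $t\le n^{1/20}$. For every $\lambda\in\mathbb R$,
$$t^{-3/2}\log\mathbb E\exp\big(\lambda t^{1/2}\chi^+\big)\longrightarrow(\lambda^+)^3/12.$$
This follows from Proposition 5.2 if $\lambda>0$, and from tightness of $\chi$ if $\lambda\le0$. The limit is finite and differentiable on $\mathbb R$. By the Gärtner–Ellis theorem [DZ98, Theorem 2.3.6], $\chi^+/t$ satisfies a large deviation principle with speed $t^{3/2}$. The rate function is the Legendre transform of the limit, namely $\frac43x^{3/2}$ for $x\ge0$. This proves (1.5).

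Finally, for a large constant $t_0$ and all large $n$, we have $\mathbb P(\chi\le t_0)\ge1/2$. By (1.5), we also have $\mathbb P(\chi>t_0+1)\ge c$. Therefore $\operatorname{Var}\chi\ge c$. ∎

## 6. Transversal fluctuations

From now on $s=\gamma/2$, $\ell=\ell_s$ and $\tau=\tau_s$, and $\delta$ is such that $s$ is interior to $S_\delta$. Since $\Psi(r)=\Psi(D-r)$, we have $m(s)=0$. Thus $\ell$ is constant on $L_n$.

### 6.1. The upper bound

*Proof of (1.6).* A point with $|\tau|>tn^{2/3}$ lies in a block with $|b|\ge t/2$. Taking $J=Z$ in Section 4, we get
$$Q_n\big(|k-n\xi_*|>tn^{2/3}\big)\le(n+1)\exp\big(2n^{1/3}(\mathcal A-M-c_0t^2/8)\big).$$
The claim follows from (4.2) and Proposition 4.2(i). ∎

### 6.2. Locality

Fix a large $N$, and let $r=\lfloor N^{-3/2}n\rfloor$, so that $Nr^{2/3}\le n^{2/3}$. Consider the slab $\Sigma=\{w:n-r\le\langle w\rangle<n\}$.

**Lemma 6.1.** Let $\mathcal Y$ be an interval of $L_n$. Let $U\subset\Sigma$ be a deterministic set such that $|\tau(w)-\tau(y)|\ge n^{2/3}$ for all $w\in U$ and $y\in\mathcal Y$. Let $B'$ be obtained from $B$ by independently resampling the weights in $U$, and mark its partition functions with a prime. Suppose that either $J=Z$ and $x=0$, or $J=G$ and $\langle x\rangle=n-r$. Then, as $n\to\infty$, with probability at least $1-Ce^{-cN^{3/2}}-o(1)$,
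$$|J(x,y)-J'(x,y)|\le e^{\ell(y-x)}\qquad\text{for all }y\in\mathcal Y.$$
The constants do not depend on $N$.

*Proof.* Replacing the weights one level at a time gives
$$J(x,y)-J'(x,y)=\sum_{w\in U,\ \langle w\rangle>\langle x\rangle}J(x,w)\,(B_w-B'_w)\,G'(w,y).\tag{6.1}$$
We bound $G'(w,y)$ uniformly by extending $w$ backwards to a fixed source, a device used in [BSS14].

For $i\in\mathbb Z$, let $\Sigma_i=\{w\in\Sigma:|\tau(w)-ir^{2/3}|\le r^{2/3}/2\}$. Let $d_ir^{2/3}$ be the distance from $ir^{2/3}$ to $\tau(\mathcal Y)$. If $\Sigma_i$ meets $U$, then $d_i\ge N/2$. For such $i$ and a small constant $c_1$, let $E_i$ be the event that
$$\log|G'(w,y)|-\ell(y-w)>-c_1d_i^2r^{1/3}\qquad\text{for some }w\in\Sigma_i,\ y\in\mathcal Y.$$
On $E_i$, select such a pair with $\langle w\rangle$ maximal, breaking ties by a fixed rule. The event that a given pair $(w,y)$ is selected depends only on weights at levels above $\langle w\rangle$.

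Fix a site $o$ of level $n-2r$ with $|\tau(o)-ir^{2/3}|\le1$. By (2.2), $f(w-o)\ge\ell(w-o)-Cr^{1/3}$. Apply Proposition 5.1 to $Z'(o,w)$, and (3.1) at $w$. With probability at least $1/2$ given the selected pair,
$$\log|Z'(o,y)|-\ell(y-o)\ge-(c_1d_i^2+C)r^{1/3}.$$
On the other hand, $|\tau(y-o)|\ge d_ir^{2/3}-1$. If $c_1$ is small, this forces $\mathcal A\ge cd_i^2-C$, where $\mathcal A$ refers to the source $o$ and the line $o+L_{2r}$. By (4.2), $\mathbb P(E_i)\le Ce^{-cd_i^2}$. These probabilities sum to at most $Ce^{-cN^2}$.

So, outside an event of that probability, for all $w\in U$ and $y\in\mathcal Y$,
$$\log|G'(w,y)|-\ell(y-w)\le-c_1N^2r^{1/3}/4\le-c_1N^{3/2}n^{1/3}/5.$$
By Corollary 3.3, except with probability $Ce^{-cN^{3/2}}$, every $w$ in (6.1) satisfies
$$\log|J(x,w)|-\ell(w-x)\le c_1N^{3/2}n^{1/3}/10.$$
At most $(n+1)^2$ sites $w$ contribute to (6.1). With probability $1-o(1)$, all of them satisfy $\log|B_w-B_w'|\le n^{1/4}$. Inserting these three bounds into (6.1) proves the lemma. ∎

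### 6.3. The lower bound

*Proof of (1.7).* Fix $t\ge1$, and set
$$\mathcal Y=\{y\in L_n:|\tau(y)|\le tn^{2/3}\},\qquad U=\{w\in\Sigma:\tau(w)\ge(t+1)n^{2/3}\}.$$
Choose $z\in L_{n-r}$ and $y^*\in L_n$ whose transversal coordinates are within $1$ of $(t+3)n^{2/3}$. Obtain $B'$ from $B$ by resampling $U$, and $B''$ from $B$ by resampling $\Sigma\setminus U$, using independent copies.

Let $\mathcal O$ be the event that
$$\max_{y\in\mathcal Y}\big(\log|Z'(0,y)|-\ell(y)\big)\le Ln^{1/3}\qquad\text{and}\qquad\log|Z(0,z)|-\ell(z)\ge-Ln^{1/3}.$$
By (4.2), (2.2) and Proposition 5.1, we can choose $L=L(t)\ge1$, independent of $N$, so that $\mathbb P(\mathcal O)\ge1/2$. Let $\mathcal G$ be the event that
$$\log|G''(z,y^*)|-\ell(y^*-z)\ge(2L+3)n^{1/3}.$$
The scale $\sigma(y^*-z)$ is of order $N^{-1/2}n^{1/3}$. Hence (2.2) and (1.5) for $G$ give $\mathbb P(\mathcal G)\ge\exp(-CL^{3/2}N^{3/4})$ when $N$, and then $n$, is large.

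The event $\mathcal O$ uses the original weights only outside $U$, and $\mathcal G$ uses them only inside $U$. So the two events are independent.

Intersect $\mathcal O\cap\mathcal G$ with three more events:

- the conclusion of Lemma 6.1 for $Z(0,\cdot)$, the interval $\mathcal Y$ and the set $U$;
- its conclusion for $G(z,\cdot)$, the interval $\{y^*\}$ and the set $\Sigma\setminus U$;
- the event $\Delta_Z(0,z,y^*)\le n^{1/3}$, which has probability $1-o(1)$ by (3.1).

The intersection has probability at least
$$\tfrac12\exp\big(-CL^{3/2}N^{3/4}\big)-Ce^{-cN^{3/2}}-o(1).$$
For a large fixed $N$, this has a positive limit. On the intersection,
$$\max_{y\in\mathcal Y}|Z(0,y)|\le2e^{\ell(y^*)+Ln^{1/3}},\qquad|Z(0,y^*)|\ge\tfrac12e^{\ell(y^*)+(L+2)n^{1/3}}.$$
Therefore $Q_n(|k-n\xi_*|\le tn^{2/3})\le16(n+1)e^{-4n^{1/3}}$. This proves (1.7) and completes the proof of Theorem 1.5. ∎
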